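# Order-one instability of concave Prandtl layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A concave shear layer is spectrally stable for the Euler equations, but small viscosity destabilizes it. It has been open whether this slow instability can reach an amplitude independent of the viscosity. We prove that it can, in two dimensions, for a $C^\infty$-dense set of concave profiles. Perturbations of the data and the force of size $\nu^N$ in $H^N$ then destroy Prandtl's expansion in $L^\infty$ within time $O(\nu^{1/4}\log\nu^{-1})$. For a generic strictly concave profile, the expansion has no rate of convergence at all. We also prove an order-one instability of stationary layers in three dimensions, with no perturbation of the force.

## 1. Introduction and results

Consider the Navier–Stokes equations in $\{y>0\}$:
$$\partial_tu+u\cdot\nabla u+\nabla p=\mu\Delta u+f,\qquad \nabla\cdot u=0,\qquad u|_{y=0}=0. \tag{1}$$
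Given a profile $U$, let $\bar U(s,y)$ solve $\bar U_s=\bar U_{yy}$ with $\bar U(s,0)=0$ and $\bar U(0,\cdot)=U$. Then $\bar U(\mu t,y)e_1$ solves (1) with $f=0$. Shrinking time and space by the factor $\mu$ turns it into the Prandtl layer $\bar U(t,y/\sqrt\nu)e_1$ at viscosity $\nu=\mu^2$.

### Previous results

Prandtl's expansion holds for analytic data [12], and for Gevrey perturbations of suitable concave layers [4].

For Sobolev perturbations of profiles that are unstable for the Euler equations, Grenier [5] obtained a deviation of order $\nu^{1/4}$. Grenier and Nguyen [7] obtained a deviation of order one in $L^\infty$, using data and forces of size $\nu^N$. These profiles have inflection points.

Concave profiles have only the viscous Tollmien–Schlichting instability, with growth rate of order $\mu^{1/2}$ [6, 3]. The Green function bounds of [9] were developed to carry it to the nonlinear level. With data and forces of size $\mu^N$, the known deviations are:

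- $\mu^{1/2+\epsilon}$, by Grenier and Nguyen [8], under a spectral assumption;
- $\mu^{1/4+\epsilon}$, by Bian and Grenier [2].

For stationary layers with no perturbation of the force, [8] gives $\nu^{5/8}$. Bian and Grenier [1] state the order-one problem as open. On the basis of computations for the exponential profile, they conjecture saturation at size $\mu^{1/4}$.

### New results

Let $\mathcal C$ be the set of $U\in C^\infty[0,\infty)$ such that $U''\le0$, $U^{(2j)}(0)=0$ for all $j\ge0$, and
$$\sup_y e^{\kappa y}|\partial_y^k(U-1)|<\infty\qquad(k\ge0,\ \kappa<1).$$
These seminorms make $\mathcal C$ a complete metric space. The conditions at $0$ are the compatibility conditions for the heat equation. Let $\mathcal C_\flat\subset\mathcal C$ consist of the profiles that are affine, with positive slope, on some open interval. The interval may be arbitrarily short and may lie anywhere.

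**Theorem 1.** *The set $\mathcal C_\flat$ is dense in $\mathcal C$. For each $U\in\mathcal C_\flat$ there are $\alpha,\delta>0$ with the following property. For every $N$ and all sufficiently small $\mu$, there is a smooth solution $(u,p,f)$ of (1) on $[0,T]\times(\mathbb R/\frac{2\pi}\alpha\mathbb Z)\times\mathbb R_+$, with $T\le C_N\mu^{-1/2}\log\mu^{-1}$, such that*
$$\|u(0)-Ue_1\|_{H^N}+\sup_{t\le T}\|f(t)\|_{H^N}\le\mu^N,\qquad \|u_2(T)\|_{L^p}\ge\delta\quad(1\le p\le\infty).$$

The shear flow has no vertical velocity, so $u_2$ is part of the perturbation. The constant $\delta$ depends on neither $\mu$ nor $N$.

**Corollary 2.** *Let $U\in\mathcal C_\flat$. There is $\delta>0$ such that for every $N$, along a sequence $\nu\to0$, there are solutions $u^\nu$ with viscosity $\nu$ and force $f^\nu$ on $(\mathbb R/2\pi\mathbb Z)\times\mathbb R_+$ satisfying*
$$\|u^\nu(0)-U(y/\sqrt\nu)e_1\|_{H^N}+\sup_{t\le T_\nu}\|f^\nu(t)\|_{H^N}<\nu^N \tag{2}$$
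*and $\|u_2^\nu(T_\nu)\|_{L^\infty}\ge\delta$, where $T_\nu\le C_N\nu^{1/4}\log\nu^{-1}$.*

**Corollary 3.** *Let $\mathfrak m(\nu)>0$ tend to $0$, arbitrarily slowly, as $\nu\to0$. There is a dense $G_\delta$ set of $U\in\mathcal C$, all with $U''<0$ on $(0,\infty)$, with the following property. For every $N$ there are $\nu,T_\nu<1/N$ and a solution satisfying (2) and $\|u_2^\nu(T_\nu)\|_{L^\infty}>\mathfrak m(\nu)$.*

These statements allow a force of size $\nu^N$, as do [7, 2] and the time-dependent result of [8]. They do not decide the two-dimensional problem for a prescribed strictly concave profile. In three dimensions a separate, short argument covers such profiles, for example $1-e^{-y}$. It applies to stationary layers and needs a longer time.

**Theorem 4.** *Let $U$ be smooth, with $U(0)=0$, $U'>0$ and $U''(0)<0$, and let $U-1$ decay exponentially with all its derivatives. There is $\delta>0$ such that for every $N$, along a sequence $\nu\to0$, there are solutions on $\mathbb T^2\times\mathbb R_+$ with viscosity $\nu$ and force exactly $-U''(y/\sqrt\nu)e_1$ such that*
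$$\|u^\nu(0)-U(y/\sqrt\nu)e_1\|_{H^N}\le\nu^N,\qquad \|u^\nu(T_\nu)-U(y/\sqrt\nu)e_1\|_{L^\infty}\ge\delta,$$
*with $T_\nu\le C_N\log\nu^{-1}$.*

### The idea

We use a wave whose wavenumber is of order one and whose critical level lies in the affine interval. It belongs to a smooth branch of Euler travelling waves. We show that the viscous wall layer drives the flow along this branch, with amplitude $a$ obeying
$$\dot a=\mu^{1/2}a\,\big(\sigma+O(a)+O(\mu^{1/4})\big),\qquad\sigma>0.$$
Because the Euler equations are reversible, the nonlinear correction carries the same factor $\mu^{1/2}$ as the linear term. It therefore cannot stop the growth at small amplitude.

The destabilizing effect of the wall layer on broken-line profiles goes back to Prandtl and Tietjens [16]. Large Tollmien–Schlichting waves were studied formally in [13]. The double sublayer that appears below is familiar from steady streaming [15].

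## 2. A neutral mode

Fix $U\in\mathcal C_\flat$ and an open interval $I\Subset(0,\infty)$ on which $U'$ is a positive constant. Pick $y_*\in I$ and put
$$c_*=U(y_*)>0,\qquad V=\frac{U''}{U-c_*}.$$
Since $U$ is nondecreasing, $U-c_*$ is bounded away from zero outside any neighbourhood of $y_*$. Hence $V$ is smooth, vanishes on $I$, and decays exponentially.

**Lemma 5.** *The Dirichlet operator $-\partial_y^2+V$ on $\mathbb R_+$ has a negative eigenvalue.*

*Proof.* Let $Q$ be its quadratic form, and let $F_s=(U-c_*)_+e^{-sy}$. Since $(U-c_*)''=V(U-c_*)$, integration by parts gives
$$Q(F_s)=s^2\int_{y_*}^\infty(U-c_*)^2e^{-2sy}\,dy=O(s).$$
Take $\zeta\in C_c^\infty(I)$ with $\zeta(y_*)=1$. Then $Q(F_s,\zeta)\to-U'(y_*)<0$ as $s\to0$. Thus $Q(F_s+t\zeta)<0$ if we choose first $t>0$ and then $s>0$ small. The essential spectrum is $[0,\infty)$. ∎

Let $-\alpha^2$ be the lowest eigenvalue. It is simple, and its eigenfunction $\phi$ can be taken positive, with $\phi'(0)>0$. All derivatives of $\phi$ are $O(e^{-\alpha y})$. By concavity,
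$$M:=\int_0^\infty\frac{-U''\phi^2}{(U-c_*)^2}\,dy>0,\qquad \sigma:=\Big(\frac{\alpha}{2c_*}\Big)^{1/2}\frac{\phi'(0)^2}{M}>0. \tag{3}$$

Fix $\kappa>0$ with $\kappa^2<\min(1,\alpha^2,\sigma,\alpha c_*/2)$. Choose two smooth cutoffs:

- $\chi$ vanishes near $y_*$, and $1-\chi$ has compact support in $I$;
- $\theta$ equals $1$ near $0$ and has compact support in $[0,\inf I)$.

Set $\beta=-\chi/(U-c_*)$. Then
$$U''\beta=-V,\qquad\beta(0)=\frac1{c_*},\qquad\int_0^\infty\phi\,(\partial_y^2-\alpha^2)(\beta\phi)\,dy=\int_0^\infty V\beta\phi^2\,dy=M. \tag{4}$$

Functions of $x$ are now $2\pi/\alpha$-periodic. We write $\langle F\rangle$ for the mean in $x$, $\tilde F=F-\langle F\rangle$, and $\partial_x^{-1}$ for the primitive with zero mean. "Even" and "odd" refer to $x$.

## 3. The ansatz

### Coordinates

Put $\varepsilon=\mu^{1/4}$. We work in a frame moving horizontally with speed $c(t)$, and write $(u_1-c,u_2)=(\Psi_y,-\Psi_x)$. Change variables by $y=\eta+\xi(t,x,\eta)$, and let $\Phi(t,x,\eta)$ be $\Psi$ in the new variables. Set
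$$J=1+\xi_\eta,\qquad \mathcal D=\partial_x-\xi_xJ^{-1}\partial_\eta,\qquad\Delta_\xi=\mathcal D^2+(J^{-1}\partial_\eta)^2,$$
$$q=\Phi_\eta/J,\qquad\omega=\Delta_\xi\Phi,\qquad\Omega=\bar U_y(\mu t,\eta),\qquad\varpi=\omega-\Omega,\qquad K=\xi_t+\Phi_x.$$
The residual $R$ of the unforced vorticity equation satisfies
$$JR=J\omega_t+\Phi_\eta\omega_x-K\omega_\eta-\varepsilon^4J\Delta_\xi\omega.$$
Equivalently,
$$JR=E-K_\eta\varpi-K\omega_\eta,\qquad E:=\partial_t(J\varpi)+\partial_x(\Phi_\eta\varpi)-\varepsilon^4J(\Delta_\xi\omega-\Omega_{\eta\eta}). \tag{5}$$
If $\xi=K=0$ at $\eta=0$, the no-slip condition reads $q=-c$ there.

### Unknowns

All unknowns depend on time through the logarithmic amplitude $b=\log a\in(-\infty,b_0]$ and through $\tau=\varepsilon^3t$. We impose $\dot b=\varepsilon^2g$ with $g$ unknown, so that
$$\partial_t=\varepsilon^2(g\,\partial_b+\varepsilon\,\partial_\tau).$$
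The number $b_0\ll0$ will be fixed independently of $N$ and $\varepsilon$.

Let $\mathcal B$ be the smooth functions of $b$ that are bounded with all derivatives. Let $\mathcal S$ be the smooth functions of $(b,x,z)$, $z\ge0$, whose derivatives of every order, including zero, are $O(e^{b-\kappa'z})$ for every $\kappa'<\kappa$. Here $z$ stands for $\eta$, $Y=\eta/\varepsilon$ or $Z=\eta/\varepsilon^2$. The class $\mathcal S$ is preserved by multiplication by $z$, and by the operators $\int_z^\infty$ and $\int_{-\infty}^b$. Symbols such as $O(a^2)$ include derivatives and the appropriate decay.

Given $w(\eta),m(Y),n(Z)$, which also depend on $(b,\tau,x)$, define
$$\begin{aligned}\xi&=\beta\tilde w+\theta(\eta)\Big(\varepsilon\int_0^{\eta/\varepsilon}\tilde m\,dY+\varepsilon^2\int_0^{\eta/\varepsilon^2}\tilde n\,dZ\Big),\\ \Phi&=\int_0^\eta(\bar U(\varepsilon\tau,\cdot)-c)+w-\chi\tilde w-\varepsilon\int_{\eta/\varepsilon}^\infty\langle m\rangle\,dY-\varepsilon^2\int_{\eta/\varepsilon^2}^\infty\langle n\rangle\,dZ-\partial_x^{-1}\xi_t.\end{aligned} \tag{6}$$
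We always require $\tilde w|_{\eta=0}=0$. Then $\xi|_{\eta=0}=0$, and
$$K=(1-\chi)w_x\quad\text{is supported in }I. \tag{7}$$
Thus the curves $\eta=\mathrm{const}$ move with the fluid outside $I$.

We add an unknown $\rho(b,\tau,x,\eta)$ for the outer vorticity perturbation, and require it to vanish for $\eta\in I$. We write
$$w=w^++\varepsilon^2w^-,\qquad m=m^++\varepsilon^2m^-,\qquad\rho=\rho^++\varepsilon^2\rho^-,$$
where the $+$ terms are even and the $-$ terms are odd. No parity is imposed on $n$. Let $\ell_+$ and $\ell_-$ be the coefficients of the $L^2$ projections on $\phi\cos\alpha x$ and $\phi\sin\alpha x$. We fix the amplitude and the phase by $\ell_+(w^+)=a$ and $\ell_-(w^-)=0$.

The full unknown is a formal series
$$X=(\rho^\pm,w^\pm,m^\pm,n,c,g)=\sum_{k\ge0}\varepsilon^kX_k.$$
Each $X_k$ is a polynomial in $\tau$. Its coefficients lie in $\mathcal B$ for the components $c,g$, and in $\mathcal S$ for the others.

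### Three-scale series

Expand $\bar U(\varepsilon\tau,\eta)$ as $\sum_j(\varepsilon\tau)^jU^{(2j)}(\eta)/j!$. As a formal series, $\Omega$ is then constant on $I$.

Every quantity above becomes a sum $F=F^{(0)}(\eta)+F^{(1)}(Y)+F^{(2)}(Z)$ of Laurent series in $\varepsilon$, in which the last two terms decay in their variable. Define
$$F^{[1]}=F^{(0)}(\varepsilon Y)+F^{(1)}(Y),\qquad F^{[2]}=F^{[1]}(\varepsilon Z)+F^{(2)}(Z),$$
expanded by Taylor's formula. Products and quotients are computed separately for $F^{(0)}$, $F^{[1]}$ and $F^{[2]}$, and the layer terms are recovered by subtraction. The boundary value of $F$ is $F^{[2]}(0)$.

**Proposition 6.** *If $b_0$ is sufficiently negative, there is a formal series $X$ such that*
$$\omega^{(0)}-\Omega-\rho=0,\qquad E=0,\qquad(q+c)|_{\eta=0}=0. \tag{8}$$
*Its leading term is independent of $\tau$ and satisfies*
$$w^+=a\phi\cos\alpha x+O(a^2),\qquad c=c_*+O(a),\qquad g=\sigma+O(a). \tag{9}$$

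Sections 4 and 5 prove this proposition. In $E^{(0)}$ we replace $\varpi$ by $\rho$ and $\omega$ by $\Omega+\rho$, as the first equation in (8) permits. After this replacement, $E^{(0)}$ vanishes on $I$ for every $X$.

## 4. The system at $\varepsilon=0$

Call a power series *admissible* if its odd part is divisible by $\varepsilon^2$. We then write it as $F^++\varepsilon^2F^-$. Products and quotients of admissible series are admissible, as are $F_{xx}$, $F_xG_x$, and $\varepsilon^2$ times any power series. By (6), the series $\xi^{(0)},\Phi^{(0)},\omega^{(0)}$ and $\xi^{[1]},J^{[1]},q^{[1]}$ are admissible.

Since $\xi$ vanishes at the wall, $\xi^{[1]}=O(\varepsilon)$ and $\xi^{[2]}=O(\varepsilon^2)$. So $\mathcal D$ contains no negative power of $\varepsilon$ in either layer. In the $Y$-layer,
$$\mathcal D\Phi=-\xi_t-\xi_xq=\varepsilon\,(\text{odd})+O(\varepsilon^2).$$
Hence $\mathcal D^2\Phi=\varepsilon\,(\text{even})+O(\varepsilon^2)$ there, which is admissible. It follows that, in the respective layers,
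$$\varepsilon\varpi^{[1]}=J^{-1}q_Y+\varepsilon\,(\text{admissible}),\qquad\varepsilon^2\varpi^{[2]}=J^{-1}q_Z+O(\varepsilon). \tag{10}$$

By (5) and (10), each of the following is a power series in $\varepsilon$:

- the even part of $\omega^{(0)}-\Omega-\rho$, and $\varepsilon^{-2}$ times its odd part;
- $E^{(0)}_{\rm odd}$ and $\varepsilon^{-2}E^{(0)}_{\rm even}$;
- $\varepsilon E^{(1)}_{\rm odd}$ and $\varepsilon^{-1}E^{(1)}_{\rm even}$;
- $\varepsilon^2E^{(2)}$ and $(q+c)|_{\eta=0}$.

Denote this list by $\mathcal F(X,\varepsilon)$. Then (8) is the equation $\mathcal F=0$.

The coefficients of $\mathcal F$ are polynomials in $\tau$ with values in $\mathcal S$, or in traces of $\mathcal S$ for the last entry. Indeed, they are rational expressions whose denominators are powers of the leading terms of $J$, which equal $1+O(a)$. They vanish when $w=m=n=\rho=0$, whatever $c$ and $g$ are, because the shear flow is an exact solution. Each outer or layer term therefore contains a factor in $\mathcal S$ in its own variable. The remaining factors are bounded, up to powers of $Y$ or $Z$.

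We now write out $\mathcal F(X,0)=0$. Put
$$\xi_0=\beta\tilde w^+,\qquad\Phi_0=\int_0^\eta(U-c)+w^+-\chi\tilde w^+,\qquad \mathcal N(w^+,c)=\Delta_{\xi_0}\Phi_0-U'.$$
Let $\mathcal A$ be the derivative of $\xi\mapsto\Delta_\xi\Phi_0$ at $\xi_0$. The leading terms of $J$ and $\Phi_\eta$ on the three scales are
$$\begin{aligned}J_0&=1+\partial_\eta\xi_0,&J_1&=J_0|_{\eta=0}+\tilde m^+,&J_2&=J_1|_{Y=0}+\tilde n,\\ P_0&=\partial_\eta\Phi_0,&P_1&=P_0|_{\eta=0}+\langle m^+\rangle,&P_2&=P_1|_{Y=0}+\langle n\rangle.\end{aligned}$$
Set $q_i=P_i/J_i$, $\bar q_0=q_0|_{\eta=0}$ and $\bar q_1=q_1|_{Y=0}$. Let $d$ be the odd part of $\int_0^\infty n\,dZ$.

Finally, let $P_0^-$ and $q_1^-$ be the leading terms of $(\Phi_\eta^{(0)})^-$ and $(q^{[1]})^-$. We only need to know that
$$q_1^-=-q_1m^-/J_1+\text{terms independent of }m^-. \tag{11}$$

The system at $\varepsilon=0$ is
$$\partial_x(P_0\rho^+)=0,\qquad g\,\partial_b(J_0\rho^+)+\partial_x(P_0\rho^-+P_0^-\rho^+)=0, \tag{A}$$
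$$\mathcal N(w^+,c)=\rho^+, \tag{B}$$
$$\partial_x\partial_Y(q_1^2)=0, \tag{C}$$
$$\tfrac12\partial_x(q_2^2-\bar q_1^2)=(J_2^{-1}\partial_Z)^2q_2,\qquad q_2|_{Z=0}=-c, \tag{D}$$
$$\mathcal N_w(w^+,c)w^--g\,\Delta_{\xi_0}\partial_x^{-1}\partial_b\xi_0+\mathcal A(\theta d)=\rho^-, \tag{E}$$
$$g\,\partial_b(q_1-\bar q_0)+\partial_x\big(q_1q_1^--(q_1q_1^-)|_{Y=\infty}\big)=(J_1^{-1}\partial_Y)^2q_1. \tag{F}$$
Here (B) and (E) come from $\omega^{(0)}-\Omega-\rho$, and (A) comes from $E^{(0)}$. Equations (C) and (F) come from $E^{(1)}$, and (D) comes from $E^{(2)}$ and the boundary condition. We integrated (D) and (F) once from infinity, which is a bijection of $\mathcal S$.

Suppose that $X_0$ solves (A)–(F). The coefficient of $\varepsilon^k$ in $\mathcal F$ is
$$\partial_X\mathcal F(X_0,0)X_k+\text{terms involving only }X_0,\dots,X_{k-1}.$$
Neither $\tau$ nor $\partial_\tau$ occurs in (A)–(F), so each power of $\tau$ can be treated separately. To prove Proposition 6, it therefore suffices to solve (A)–(F) with (9), and to show that the linearized system is solvable for all right-hand sides in the classes just described, with the corresponding parities and supports.

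## 5. Solving the system and its linearization

### Three model problems

We use the Hölder spaces $C^{2+1/2}$ and $C^{1/2}$ with the weight $e^{\kappa'z}$, where $\kappa/2\le\kappa'\le\kappa$. In (ii) and (iii) below these are the parabolic Hölder spaces, with time variables $-x$ and $b$ respectively. In (iii) the weight is $e^{\kappa'Y-b}$, on $b\le b_0$. Boundary values lie in the corresponding trace spaces.

**Lemma 7.** *The following maps are isomorphisms, with inverses bounded uniformly in $\kappa'$ and $b_0$. The unknowns $\lambda$ and $h$ are real numbers.*

(i) *For $e_+=\cos\alpha x$ or $e_-=\sin\alpha x$, and $w$ of the same parity with $\tilde w|_{\eta=0}=0$:*
$$(w,\lambda)\mapsto\big(\Delta w-V\tilde w+\lambda\Delta(\beta\phi e_\pm),\ \ell_\pm(w)\big).$$

(ii) $(v,h)\mapsto\big(c_*v_x+v_{ZZ},\ v|_{Z=0}-h/(2c_*)\big)$.

(iii) $\gamma\mapsto(\sigma\gamma_b-\gamma_{YY},\ \gamma|_{Y=0})$.

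*Proof.* (i) The mean of $w$ is found by integrating twice from infinity. On functions with zero mean, the Dirichlet Laplacian is invertible because $\kappa<\alpha$, and $V$ is a compact perturbation. Since $-\alpha^2$ is the lowest eigenvalue of $-\partial_y^2+V$, the kernel of $\Delta-V$ in the given parity is spanned by $\phi e_\pm$. The index is zero, so the range is the orthogonal complement of $\phi e_\pm$. By (4), $\Delta(\beta\phi e_\pm)$ lies outside this range.

(ii) The mean of $v$ is found by integrating twice from infinity, and the mean of the boundary datum then gives $h$. For the mode $e^{ik\alpha x}$ with $k\ne0$, the characteristic roots have real parts $\pm(|k|\alpha c_*/2)^{1/2}$, which exceed $\kappa$ in modulus. So the Dirichlet problem is uniquely solvable with the required decay. Schauder estimates give the Hölder bound.

(iii) Conjugating by the weight gives the operator $\sigma\partial_b-\partial_Y^2+2\kappa'\partial_Y+(\sigma-\kappa'^2)$. Since $\sigma>\kappa^2$, the maximum principle and Schauder estimates apply. ∎

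**Perturbation and regularity.** The problems in Steps 2, 4, 5 and 6 below, and their linearizations, differ from one of these models by a term whose Lipschitz constant is $O(a)$ on the relevant ball. For $b_0$ sufficiently negative, they are solved by contraction.

Higher regularity requires no further decrease of $b_0$. Difference quotients in $b$ and $x$ satisfy linear problems that are again $O(a)$ perturbations of the same model. By induction, all $(b,x)$-derivatives obey bounds in the same weighted spaces.

Each equation can then be solved for the second $z$-derivative of the unknown, and this gives the remaining derivatives. In the outer problem these terms have the form $A_1\tilde w_{\eta\eta}+A_2\langle w\rangle_{\eta\eta}$ with $A_i=1+O(a)$. One divides by $A_1$ and averages, which separates the two. Thus data in $\mathcal S$ give solutions in $\mathcal S$.

The linearized system is triangular in the order of the following steps. In each step we therefore solve the nonlinear equation, and invert its linearization in the unknowns of that step. A dot on an unknown denotes its variation.

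### Step 1: outer vorticity

Take $\rho^\pm=0$. Since (A) is linear and homogeneous in $\rho^\pm$, its linearization involves only $\dot\rho^\pm$. Let $f_1$ (odd) and $f_2$ (even) be right-hand sides in $\mathcal S$ that vanish on $I$.

Outside the support of $1-\chi$, the function $P_0$ is independent of $x$ and bounded away from zero. The first equation gives the part of $\dot\rho^+$ with zero mean. The mean of the second gives
$$\langle J_0\dot\rho^+\rangle=\int_{-\infty}^b g^{-1}\langle f_2\rangle\,db'.$$
This determines $\langle\dot\rho^+\rangle$, because $\langle J_0\rangle=1$. The rest of the second equation gives the odd function $\dot\rho^-$. Both functions lie in $\mathcal S$ and vanish on $I$. We have used (9) here; its proof below needs only $\rho^\pm=0$.

### Step 2: the travelling wave

We have $\mathcal N(0,c)=0$ for all $c$. At the shear flow, the variation of $\Delta_\xi\Phi$ is
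$$\Delta\big(\dot\Phi-(U-c)\dot\xi\big)+U''\dot\xi. \tag{12}$$
Consequently
$$\mathcal N_w(0,c)w=\Delta w-V\tilde w+(c-c_*)\Delta(\beta\tilde w).$$

As in the Crandall–Rabinowitz argument, put $w^+=aW$ and solve $a^{-1}\mathcal N(aW,c)=0$ with $\ell_+(W)=1$. At $a=0$ there is the solution $(W,c)=(\phi\cos\alpha x,c_*)$, and the derivative there is model (i). This gives the first two formulas in (9).

The linearization of (B) is $\mathcal N_w\dot w^++(a^{-1}\mathcal N_c)(a\dot c)$, with $\ell_+(\dot w^+)=0$. It is an $O(a)$ perturbation of (i), with $\lambda=a\dot c$. Data in $\mathcal S$ are $O(a)$, so $\dot w^+\in\mathcal S$ and $\dot c\in\mathcal B$.

Since $\beta(0)=1/c_*$, we also obtain
$$\bar q_0=-c+a\phi'(0)\cos\alpha x+O(a^2). \tag{13}$$

### Step 3: layer variables

For $i=1,2$, the function $P_i$ is independent of $x$, and $\langle J_i\rangle=1$. Thus
$$P_i=\langle q_i^{-1}\rangle^{-1},\qquad J_i^{-1}=q_i\langle q_i^{-1}\rangle. \tag{14}$$
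As $q_i$ is close to $-c_*\ne0$, we may replace the unknowns $m^+$ and $n$ by
$$B=q_1^2-\bar q_0^2\quad(\text{even}),\qquad v=q_2-\bar q_1.$$
By (14), this change of unknowns, its inverse and their linearizations all preserve $\mathcal S$.

Equation (C) is $\partial_x\partial_YB=0$, so we take $\tilde B=0$. Its linearization, with an odd right-hand side, is solved by one integration in $Y$ and one in $x$.

It remains to determine $\langle B\rangle$. Its boundary value $h=\langle B\rangle|_{Y=0}$ is found in Step 4, and its values for $Y>0$ in Step 6.

### Step 4: the wall layer

Now $\bar q_1=-(\bar q_0^2+h)^{1/2}$, and (D) reads
$$\partial_x\big(\bar q_1v+\tfrac12v^2\big)=(J_2^{-1}\partial_Z)^2v,\qquad v|_{Z=0}+\bar q_1+c=0,$$
with $J_2$ given by (14). At $a=0$ and $(v,h)=(0,0)$, its derivative in $(v,h)$ is model (ii), up to a sign. So there is a solution $(v,h)=O(a)$, and the linearization there is invertible.

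By (13), $h=O(a^2)$ and
$$v=-a\phi'(0)\operatorname{Re}e^{i\alpha x-rZ}+O(a^2),\qquad r=(\alpha c_*)^{1/2}e^{-i\pi/4}.$$
By (14), $\tilde n=\tilde v/c_*+O(a^2)$. Integrating in $Z$ and taking the odd part gives
$$d=\frac{a\,\phi'(0)}{c_*(2\alpha c_*)^{1/2}}\sin\alpha x+O(a^2). \tag{15}$$

### Step 5: the growth rate

Equation (E) is linear in $(w^-,g)$, and
$$\Delta_{\xi_0}\partial_x^{-1}\partial_b\xi_0=\frac a\alpha\big(\Delta(\beta\phi\sin\alpha x)+O(a)\big).$$
So (E) is an $O(a)$ perturbation of the odd case of (i), with $\lambda=-ag/\alpha$. Any odd right-hand side in $\mathcal S$ gives $w^-\in\mathcal S$ and $g\in\mathcal B$. This solves both (E) and its linearization.

We now compute $g$. By (12),
$$\mathcal A(\theta d)=-(\Delta-V)\big((U-c_*)\theta d\big)+O(a^2).$$
For any smooth decaying function $F(\eta)$, integration by parts gives
$$\int_0^\infty\phi\,(F''-\alpha^2F-VF)\,d\eta=F(0)\phi'(0).$$
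Take the $\sin\alpha x$ coefficient of (E) and integrate it against $\phi$. Since $w^-|_{\eta=0}=0$, the $w^-$ term contributes $O(a^2)$. Using (4) and (15), we get
$$-\frac{a\,g}{\alpha}M+\frac{a\,\phi'(0)^2}{(2\alpha c_*)^{1/2}}=O(a^2).$$
Hence $g=\sigma+O(a)$, with $\sigma>0$ given by (3). This completes (9).

### Step 6: the mean flow in the $Y$-layer

Use $\gamma=\langle q_1-\bar q_0\rangle$ as the unknown in place of $\langle B\rangle$. This is allowed because $\partial\gamma/\partial\langle B\rangle=\langle1/(2q_1)\rangle\ne0$.

When $\tilde B=0$, the quantity $J_1^{-1}\partial_Yq_1=B_Y/(2P_1)$ is independent of $x$. Multiplying it by $J_1$ and averaging shows that it equals $\gamma_Y$. The mean of (F) is therefore
$$g\,\gamma_b=k(b,\gamma)\,\gamma_{YY},\qquad\gamma|_{Y=0}=\langle\bar q_1-\bar q_0\rangle,$$
where $k=\langle q_1\rangle\langle q_1^{-1}\rangle=1+O(a)$. The boundary value is known from Step 4. This problem and its linearization in $\gamma$ are $O(a)$ perturbations of (iii).

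### Step 7: the odd part of the $Y$-layer

By (11), the remaining part of (F) has the form $\partial_x(q_1^2m^-/J_1)=F$. Here $F\in\mathcal S$ is already determined, is even, and has zero mean. This gives an odd $m^-\in\mathcal S$. The same formula inverts the linearization.

Proposition 6 is proved. The same linear operator is inverted at every order in $\varepsilon$, so $b_0$ does not depend on the order. ∎

## 6. Proofs of Theorem 1 and the corollaries

### The solution

Decrease $b_0$ once more, so that for $b\le b_0$ the leading terms satisfy $g\ge2\sigma/3$ and $|J_i-1|\le1/20$. By (9), we may also arrange that
$$|\partial_xw^+|\ge2\delta_1>0\quad\text{at }b=b_0, \tag{16}$$
for the leading term of $w^+$, on a fixed rectangle around $(\pi/(2\alpha),y_*)$ on which $\chi=0$.

Fix a large integer $L$ and replace $X$ by $\sum_{k\le L}\varepsilon^kX_k$. Define actual functions $\xi,\Phi$ by (6), using the true heat solution $\bar U$. For small $\varepsilon$, $b\le b_0$ and $0\le\tau\le1$, we have $g\ge\sigma/2$ and $1/2\le J\le2$. In particular $\eta\mapsto\eta+\xi$ is a diffeomorphism of $\mathbb R_+$.

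Solve $\dot b=\varepsilon^2g$ with $b(0)=L\log\varepsilon$. Then $b$ reaches $b_0$ at a time
$$T\le2\sigma^{-1}L\,\varepsilon^{-2}\log\varepsilon^{-1},$$
and $\tau=\varepsilon^3t\le1$ up to that time.

Write $F=O_*(\varepsilon^L)$ if, for each $k$, the spatial derivatives of $F$ of order at most $k$ are bounded by $C_{k,L}\,\varepsilon^{L-C_k}e^{-\kappa\eta/2}$, with $C_k$ independent of $L$. This property is unaffected by passing from $\eta$ to $y$.

The three-scale series are asymptotic expansions of the actual functions. Indeed, each Taylor remainder in a layer contains a factor $(\varepsilon Y)^j$ or $(\varepsilon Z)^j$, multiplied by a function that decays exponentially in the same variable. Each $\eta$-derivative costs at most $\varepsilon^{-2}$. The Taylor expansion of $\bar U$ in time is valid, with exponentially decaying remainders, because the odd extension of $U$ is smooth and its derivatives decay exponentially.

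Hence (8) gives $E=O_*(\varepsilon^L)$. On $I$, we have $\rho=0$, the layer terms are exponentially small, and $\Omega$ is constant to infinite order. So $\varpi$ and $\omega_\eta$ are $O_*(\varepsilon^L)$ on $I$. By (5) and (7),
$$R=O_*(\varepsilon^L). \tag{17}$$

The boundary defect $e=(\Phi_\eta+cJ)|_{\eta=0}$ is $O(\varepsilon^L)$ with all its derivatives. Replace $\Phi$ by $\Phi-\eta\theta(\eta)e$. Then the no-slip condition holds exactly, and (17) remains true.

Let $u$ be the resulting velocity in the original frame, and define
$$f=\Big(-\int_y^\infty R\,dy',\ 0\Big).$$
Consider the field $\partial_tu+u\cdot\nabla u-\mu\Delta u-f$. It is curl free, and it decays as $y\to\infty$. The mean of its first component is therefore independent of $y$, and so is zero. Thus the field is the gradient of a periodic function, and $u$ solves (1) with force $f$.

By (17), $f=O_*(\varepsilon^L)$. Since $a(0)=\varepsilon^L$, we also have $u(0)-Ue_1=O_*(\varepsilon^L)$. Taking $L$ large gives the required $H^N$ bounds.

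On the rectangle in (16) we have $\xi=0$ and $u_2=-w_x$. So $|u_2(T)|\ge2\delta_1-O(\varepsilon)\ge\delta_1$ there, which gives the lower bound in every $L^p$.

### Density

Let $U\in\mathcal C$ and $\varrho=-U''\ge0$, so that $U(y)=\int_0^\infty\min(y,z)\varrho(z)\,dz$. Choose $\zeta\in C_c^\infty(-1,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[0,1]$. For large $j$, replace $\varrho$ by
$$\varrho_j(z)=\big(1-\zeta(z-j)\big)\varrho(z)+e^{-j}\zeta(z-j-4),$$
and divide the resulting profile by its limit at infinity. The new profile lies in $\mathcal C$ and is affine with positive slope on $(j,j+1)$. It converges to $U$ in $\mathcal C$ as $j\to\infty$. Theorem 1 is proved. ∎

### Proof of Corollary 2

Take $\mu=\alpha/j$ with $j\in\mathbb N$ large, and $\nu=\mu^2$. Set
$$u^\nu(t,x,y)=u(t/\mu,x/\mu,y/\mu),\qquad f^\nu(t,x,y)=\mu^{-1}f(t/\mu,x/\mu,y/\mu).$$
These are $2\pi$-periodic in $x$ and solve the equations with viscosity $\nu$, up to the time $T_\nu=\mu T$. The rescaling costs a fixed power of $\mu$ in $H^N$. We absorb it by applying Theorem 1 with a larger $N$. ∎

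### Proof of Corollary 3

Let $G_N$ be the set of $U\in\mathcal C$ for which the stated property holds for this $N$, with a smooth perturbation $v=u^\nu-\bar U(t,y/\sqrt\nu)e_1$ that decays exponentially with all derivatives. By the construction above, $G_N\supset\mathcal C_\flat$. So $G_N$ is dense.

To see that $G_N$ is open, keep $\nu$, $T_\nu$ and $v$ fixed and perturb $U$. If the background flow changes by $W(t,y)e_1$, the force changes by $W\partial_xv+v_2W_ye_1$. This tends to zero in $L^\infty_tH^N$ with the perturbation of $U$, and the defining inequalities are strict.

The condition $U''<0$ on $[1/N,N]$ is also open. It is dense, by taking convex combinations with the error function. Baire's theorem completes the proof. ∎

## 7. Proof of Theorem 4

We apply Squire's transformation [14] to an exact nonlinear solution. The amplification is the lift-up effect [10].

For our profiles, [3, Theorem 1.1] gives the following (see [6] for analytic profiles). For all small $\mu$ and $\mu^{1/4}\ll\alpha\ll\mu^{1/6}$, the two-dimensional linearization of (1) at $Ue_1$ has an exponentially growing mode of wavenumber $\alpha$. Fix a small $\mu$ and $\alpha=\mu^{1/5}$ such that $k=\alpha/\mu$ is an integer. These numbers do not depend on $\nu$.

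**A planar solution.** Let $\mathcal L$ be the linearized operator on $2\pi/\alpha$-periodic solenoidal $L^2$ fields. Let $A$ be the Stokes operator and $\mathbb P$ the Leray projection. The operator $\mathcal L$ generates an analytic semigroup. It differs from the generator of a contraction semigroup by the relatively compact term $v\mapsto-\mathbb P(v_2U'e_1)$.

So $\mathcal L$ has an eigenvalue $\lambda$ of maximal real part $\gamma>0$, with an eigenfunction $v_*$. The vertical component of $v_*$ is not zero, since otherwise $v_*$ would be a growing mode of the heat equation. Moreover,
$$\|(1+A)^{3/4}e^{s\mathcal L}\|\le C(1+s^{-3/4})e^{3\gamma s/2},\qquad\|v\cdot\nabla v'\|_2\le C\|(1+A)^{3/4}v\|_2\|(1+A)^{3/4}v'\|_2.$$
As in the usual unstable manifold construction [11], the equation
$$v(s)=\operatorname{Re}(e^{\lambda s}v_*)-\int_{-\infty}^se^{(s-s')\mathcal L}\,\mathbb P(v\cdot\nabla v)(s')\,ds'$$
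is solved by contraction for $s\ll0$. The integral term is $O(e^{2\gamma s})$, so $v_2\not\equiv0$. By parabolic regularity, $v=O(e^{\gamma s})$ in every $H^N$.

**A passive scalar.** Solve
$$\Theta_s+(Ue_1+v)\cdot\nabla\Theta-\mu\Delta\Theta=-v_2U',\qquad\Theta|_{y=0}=0,$$
starting from $s=-\infty$. The energy estimate and parabolic regularity give $\Theta=O(e^{\gamma s})$ in every $H^N$. Since $v_2U'\not\equiv0$, we may shift time so that $\Theta(0)\ne0$.

**The three-dimensional solution.** Use coordinates $(x,y,z)$, with $e_2$ vertical. For a large integer $l$, set
$$\nu=\frac{\alpha^2}{k^2+l^2},\qquad(C,S)=\frac{(k,l)}{\sqrt{k^2+l^2}},\qquad e=(C,0,S),\qquad e'=(S,0,-C).$$
Then $C=\sqrt\nu/\mu$ and $Ce+Se'=e_1$. Define
$$u^\nu=C\big((U+v_1)e+v_2e_2\big)+S(U+\Theta)e',$$
where the right side is evaluated at time $s=(t-T_\nu)/\mu$ and at the point $\big((kx+lz)/\alpha,\ y/\sqrt\nu\big)$.

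This field is $2\pi$-periodic in $x$ and $z$, and is constant in the direction $e'$. Its $(e,e_2)$ part solves the planar Navier–Stokes equations with viscosity $C\mu\sqrt\nu=\nu$ and force $-CU''e$. Its $e'$ component solves the corresponding advection–diffusion equation with source $-SU''$. Hence $u^\nu$ solves the three-dimensional equations with force $-U''(y/\sqrt\nu)e_1$.

At $t=T_\nu$, its distance from the layer in $L^\infty$ is at least $S\|\Theta(0)\|_\infty\ge\frac12\|\Theta(0)\|_\infty=:\delta$. At $t=0$, its distance in $H^N$ is $O(\nu^{-N/2}e^{-\gamma T_\nu/\mu})$. Taking $T_\nu=C_N\log\nu^{-1}$ with $C_N$ large completes the proof. ∎
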